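\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,enumerate,hyperref,mathtools}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Lip}{\operatorname{Lip}_0}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\sem}{\operatorname{s}}
\newcommand{\cpl}{\stackrel{c}{\hookrightarrow}}

\begin{document}
\title[Lipschitz classification of the spaces {$C([0,\alpha])$}]{On the Lipschitz classification of the Banach spaces $C([0,\alpha])$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the spaces $C([0,\alpha])$, for all ordinals $\alpha$, up to Lipschitz equivalence. The answer differs from the linear one. In particular, $C([0,\omega_1])$ is not uniformly homeomorphic to its square, while the nonisomorphic spaces $C([0,\omega_1\cdot\omega])$ and $C([0,\omega_1^2])$ are Lipschitz equivalent. We also extend the Dutrieux--Ferenczi theorem on Lipschitz-free spaces to every infinite cardinal $\kappa$: the spaces $\F(C([0,\alpha]))$ with $\kappa\cdot\omega\le\alpha<\kappa^+$ are mutually isomorphic.
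\end{abstract}

\maketitle

\section{Introduction}

The metric structure of a Banach space $X$ can be examined at three levels: the Lipschitz class of $X$, the isomorphic class of the Lipschitz-free space $\F(X)$, and that of its dual $\Lip(X)$. Each level determines the next. For $C(K)$ spaces the last level is completely understood. Dutrieux and Ferenczi \cite{DF} showed that all infinite metrizable compacta $K$ give the same space $\F(C(K))$. Candido and Kaufmann \cite{CK} took up the nonmetrizable case and proved, for a large class of compacta which includes the ordinal intervals, that $\Lip(C(K))$ depends only on the weight of $K$. Candido and Guzm\'an \cite{CG} then removed the restrictions on $K$.

Much less is known about the first two levels. Lipschitz equivalent Banach spaces need not be isomorphic, as shown in \cite{AL} and, very recently, for separable spaces in \cite{OAI}. For nonseparable $C(K)$ spaces, the known results mostly compare $C(K)$ with $c_0(\varGamma)$. Thus $C(K)$ is Lipschitz equivalent to some $c_0(\varGamma)$ exactly when $K$ has finite Cantor--Bendixson height \cite{DGZ,JLS}, and $C([0,\omega_1])$ does not embed uniformly into any $c_0(\varGamma)$ \cite{PHK}. The ordinal intervals are the classical test case. Their linear classification was completed in 1975 \cite{GO,Kis}, and the nonlinear classification for the topology of pointwise convergence was completed in \cite{GGK}.

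Here we give the Lipschitz classification of these spaces in the norm. We also determine when one of them embeds into another of the same density, and we identify the free spaces in all cases except for finite powers of $C([0,\kappa])$ with $\kappa$ regular and uncountable. Two phenomena are responsible for the answer. One is a nonlinear form of Semadeni's theorem that $C([0,\omega_1])$ is not isomorphic to its square. The other is a new Lipschitz equivalence between $c_0$-sums of an arbitrary $C(K)$ space.

Notation is fixed in Section \ref{sec:term} and the results are stated in Section \ref{sec:main}. Section \ref{sec:aux} contains the constructions and the obstructions, and Section \ref{sec:proofs} puts them together.

\section{Terminology}\label{sec:term}

Banach spaces are real, compacta are nonempty and Hausdorff, and products carry the maximum metric. We write $X\sim Y$ for isomorphic spaces, and $X\cpl Y$ when $X$ is isomorphic to a complemented subspace of $Y$. The positive cone of $c_0(\varGamma)$ is $c_0^+(\varGamma)$.

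Let $M$ and $N$ be subsets of Banach spaces, both containing $0$. We write $M\approx N$ if there is a bi-Lipschitz bijection from $M$ onto $N$ that fixes $0$. For Banach spaces this is just Lipschitz equivalence. The set of null families in $M$ indexed by $\varGamma$ is $c_0(\varGamma,M)$, and the set of continuous maps $K\to M$ is $C(K,M)$. Both constructions preserve $\approx$, with the same constants. Note that $C(K,c_0(\varGamma))$ is isometric to $c_0(\varGamma,C(K))$. For an ordinal $\alpha$ we abbreviate $C([0,\alpha])$ and $C([0,\alpha],E)$ to $C(\alpha)$ and $C(\alpha,E)$.

A map $f$ between Banach spaces is a \emph{coarse Lipschitz embedding} if, after multiplying $f$ by a constant, there is $L\ge1$ with
\begin{equation}\label{eq:coarse}
\|x-x'\|-L\le\|f(x)-f(x')\|\le L(\|x-x'\|+1)\qquad\text{for all }x,x'.
\end{equation}
Uniform homeomorphisms have this property \cite[Proposition 1.11]{BL}. A metric space is an \emph{absolute Lipschitz retract} if it is a Lipschitz retract of every metric space containing it. This is a Lipschitz invariant, and it holds for Lipschitz retracts of $\ell_\infty(\varGamma)$ \cite[Chapter 1]{BL}.

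The canonical isometry of $M$ into $\F(M)$ is denoted by $\delta$. Every Lipschitz map from $M$ into a Banach space that vanishes at $0$ extends linearly to $\F(M)$, see \cite{GK}. In particular $\F(M)\cpl\F(N)$ when $M$ is a Lipschitz retract of $N$.

Products and powers such as $\kappa\cdot\omega$, $\kappa^2$ and $\alpha^\omega$ are ordinal operations. For an infinite cardinal $\lambda$ we put $\beth_0(\lambda)=\lambda$, $\beth_{n+1}(\lambda)=2^{\beth_n(\lambda)}$ (cardinal exponentiation) and $\beth_\omega(\lambda)=\sup_n\beth_n(\lambda)$. For infinite $\mu$,
\[\beth_\omega(\mu)\le\beth_\omega(\lambda)\iff\mu<\beth_\omega(\lambda).\]
For stationary sets, elementary submodels and the Erd\H os--Rado theorem we refer to \cite{Jech}.

\section{Objective and main results}\label{sec:main}

We begin with the linear theory. Let $\alpha$ be an ordinal of infinite cardinality $\kappa$. If $\kappa$ is regular and uncountable, write $\alpha=\kappa\cdot\alpha'+\alpha''$ with $\alpha''<\kappa$ and put $\sem(\alpha)=|\alpha'|$. Otherwise put $\sem(\alpha)=0$. The work of Bessaga and Pe\l czy\'nski \cite{BP} and Semadeni \cite{Sem} led to the following result.

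\begin{theorem}[Kislyakov \cite{Kis}, Gul'ko and Os'kin \cite{GO}]\label{thm:linear}
For infinite ordinals $\alpha\le\beta$, we have $C(\alpha)\sim C(\beta)$ if and only if $\beta<\alpha^\omega$ and $\sem(\alpha)=\sem(\beta)$.
\end{theorem}

By contrast, $\Lip(C(\alpha))\sim\Lip(c_0(|\alpha|))$ for every infinite $\alpha$ \cite{CK}. This leaves a wide gap.

\smallskip
\begin{quote}\textbf{Question 1:} which of the invariants in Theorem \ref{thm:linear} are determined by the metric of $C(\alpha)$, and which by the space $\F(C(\alpha))$?
\end{quote}
\smallskip

Define
\[\sem^*(\alpha)=\begin{cases}\sem(\alpha)&\text{if $\sem(\alpha)$ is finite,}\\ \beth_\omega(\sem(\alpha))&\text{if $\sem(\alpha)$ is infinite.}\end{cases}\]
Our main result answers the first half of the question completely.

\begin{theorem}\label{thm:main}
For infinite ordinals $\alpha\le\beta$, the spaces $C(\alpha)$ and $C(\beta)$ are Lipschitz equivalent if and only if $\beta<\alpha^\omega$ and $\sem^*(\alpha)=\sem^*(\beta)$.
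\end{theorem}

The case $\alpha=\omega$ follows from \cite{JLS}. The necessity of $\beta<\alpha^\omega$ is a short deduction from \cite{LP,LPR} (Proposition \ref{prop:szlenk}). The heart of the theorem is the invariant $\sem^*$, which concerns uncountable ordinals. It also governs embeddings.

\begin{theorem}\label{thm:embed}
For ordinals $\alpha,\beta$ of the same infinite cardinality, the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $C(\beta)$ admits a bi-Lipschitz embedding into $C(\alpha)$;
\item $C(\beta)$ admits a coarse Lipschitz embedding into $C(\alpha)$;
\item $\sem^*(\beta)\le\sem^*(\alpha)$.
\end{enumerate}
\end{theorem}

Since $C(\omega_1)^n\sim C(\omega_1\cdot n)$, the two theorems have the following immediate consequences.

\begin{corollary}
\begin{enumerate}[\rm(a)]
\item The spaces $C(\omega_1)^n$, $n\ge1$, are pairwise not uniformly homeomorphic.
\item $C(\omega_1\cdot\omega)$ and $C(\omega_1^2)$ are Lipschitz equivalent but not isomorphic.
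\item If $\kappa$ is an infinite cardinal and $\kappa\le\alpha,\beta<\kappa^\omega$, then $C(\alpha)$ and $C(\beta)$ are uniformly homeomorphic if and only if they are Lipschitz equivalent.
\end{enumerate}
\end{corollary}

Part (b) comes from a principle that holds for every compactum.

\begin{theorem}\label{thm:absorb}
Let $K$ be a compactum and let $\lambda\le\mu$ be infinite cardinals with $\mu<\beth_\omega(\lambda)$. Then
\[c_0(\mu,C(K))\approx c_0(\lambda,C(K))\oplus c_0(\mu).\]
\end{theorem}

For example, $c_0(\omega_1,C([0,1]))\approx C([0,1])\oplus c_0(\omega_1)$. Both spaces are isomorphic to spaces of continuous functions on Eberlein compacta. They are not isomorphic to each other, since only the second has a separable subspace with Asplund quotient. The closest earlier result we know is an embedding, that of $c_0(2^{\aleph_0},\ell_\infty)$ into $\ell_\infty$ \cite{CCV}. The bound $\beth_\omega(\lambda)$ is optimal, by Theorem \ref{thm:embed}.

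We turn to the second half of Question 1. For $\kappa=\omega$, the next statement is the Dutrieux--Ferenczi theorem for countable compacta.

\begin{theorem}\label{thm:free}
Let $\kappa$ be an infinite cardinal. If $\kappa\cdot\omega\le\alpha<\kappa^+$, then
\[\F(C(\alpha))\sim\F(C(\kappa\cdot\omega)).\]
If $\kappa=\omega$ or $\kappa$ is singular, this holds for every $\alpha$ of cardinality $\kappa$.
\end{theorem}

Taking $\kappa=\beth_\omega(\omega)^+$, we see that $C(\kappa^2)$ and $C(\kappa\cdot\omega)$ have isomorphic free spaces, although the first has no coarse Lipschitz embedding into the second. This cannot happen for the spaces of \cite{DF}, which all embed into each other by Aharoni's theorem \cite{Ah}. We do not determine the spaces $\F(C(\kappa\cdot n))$ for $\kappa$ regular uncountable and $n$ finite. These are the only ones that Theorem \ref{thm:free} leaves out.

\section{Auxiliary Results}\label{sec:aux}

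We first prepare the proof of Theorem \ref{thm:absorb}. The two formulas in the next lemma are Pitman's transform \cite{Pit} and the carrier rule of the box-ball system \cite{TM}. The related equivalence between $c_0$ and a half-space is proved in \cite{Ball}.

\begin{lemma}\label{lem:cone}
We have $c_0\approx c_0^+$ and $[-1,1]\times c_0\approx c_0$. In particular $c_0(\varGamma)\approx c_0^+(\varGamma)$ for every infinite set $\varGamma$.
\end{lemma}

\begin{proof}
For $z=(z_n)_{n\ge1}\in c_0$ put $s_n=\sup_{k\ge n}z_k\ge0$, $b_0=s_1$ and $b_n=s_n+s_{n+1}-z_n$. Then $b\in c_0^+$. Whenever $z_n+b_n=s_n+s_{n+1}$, the relations $s_n=\max\{z_n,s_{n+1}\}$ and $s_{n+1}=\min\{b_n,s_n\}$ are equivalent. So $z\mapsto b$ is a bijection onto $c_0^+$, with inverse given by $s_n=\min\{b_0,\dots,b_{n-1}\}$ and $z_n=s_n+s_{n+1}-b_n$. Both maps are $3$-Lipschitz. The last assertion follows, since $c_0(\varGamma)$ is isometric to $c_0(\varGamma,c_0)$.

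For $(u_0,y)\in[0,1]\times c_0^+$ and $n\geq 1$ put
\[u_n=\min\{y_n,1-u_{n-1}\},\qquad y'_n=y_n+u_{n-1}-u_n.\]
Then $u_n\in[0,1]$, $u_n\to0$ and $y'\in c_0^+$. Given the second relation, the first is equivalent to $u_{n-1}=\min\{y'_n,1-u_n\}$. The forward recursion shows that $(u_n)$ is a $1$-Lipschitz function of $(u_0,y)$. The backward recursion, together with $u_n\to0$, shows that it is a $1$-Lipschitz function of $y'$. Hence $(u_0,y)\mapsto y'$ is a bi-Lipschitz embedding, and its range is closed. The range contains every finitely supported $y'\in c_0^+$: take $u_n=0$ for large $n$ and run the backward recursion. Thus $[0,1]\times c_0^+\approx c_0^+$. Now use the first part, and translate in $c_0$ to fix the origin.
\end{proof}

Let $\varLambda$ be an infinite set and let $\CC$ be the family of clopen subsets of $\{0,1\}^\varLambda$, so that $|\CC|=|\varLambda|$. For each finite $F\subset\{0,1\}^\varLambda$ and $p\in F$, fix $c(F,p)\in\CC$ with $c(F,p)\cap F=\{p\}$. When $\varLambda=\N$ we use the shortest initial segment of $p$ that gives such a set. The next lemma allots disjoint sets of members of $\CC$ to the large coordinates of a vector, in a Lipschitz way.

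\begin{lemma}\label{lem:colour}
For each map $\ell:\varGamma\to\{0,1\}^\varLambda$ there are $8$-Lipschitz functions $\rho_{\gamma,c}:c_0^+(\varGamma)\to[0,1]$, where $\gamma\in\varGamma$ and $c\in\CC$, such that for every $a\in c_0^+(\varGamma)$:
\begin{enumerate}[\rm(1)]
\item only finitely many $\rho_{\gamma,c}(a)$ are nonzero, and none if $\|a\|\le1/8$;
\item for each $c$ there is at most one $\gamma$ with $\rho_{\gamma,c}(a)\ne0$;
\item if $\ell$ is injective on the support of $a$ and $a_\gamma\ge1$, then $\rho_{\gamma,c}(a)=1$ for some $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\langle t\rangle=\min\{1,\max\{t,0\}\}$ and $\sup\emptyset=0$. Let $\rho_{\gamma,c}(a)$ be the smaller of
\[\big\langle2a_\gamma-2\sup\{a_{\gamma'}:\gamma'\ne\gamma,\ \ell(\gamma')\in c\}\big\rangle\quad\text{and}\quad\sup_A\big\langle8\min_{\gamma'\in A}a_{\gamma'}-1\big\rangle,\]
where $A$ runs over the finite subsets of $\varGamma$ with $\gamma\in A$ and $c(\ell(A),\ell(\gamma))=c$. Only subsets $A$ of the finite set $\{a>1/8\}$ contribute, which gives (1). If $\rho_{\gamma,c}(a)>0$, then $\ell(\gamma)\in c$ and $a$ has a strict maximum over $\ell^{-1}(c)$ at $\gamma$, which gives (2). For (3), take $A=\{a\ge1/4\}$ and $c=c(\ell(A),\ell(\gamma))$.
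\end{proof}

Put $H=\{h\in c_0(\Z):|h_k|\le2^k\text{ for all }k\}$. We shall read a number $t\in[-s,s]$ from a point of $H$, and overwrite it, using only coordinates of size at most $s$.

\begin{lemma}\label{lem:register}
There are Lipschitz maps $\pi(s,h)\in[-s,s]$ and $u(s,h,t)\in H$, defined for $s\ge0$, $h\in H$ and $|t|\le s$, such that $\pi(s,0)=0$, the point $u(s,h,t)$ differs from $h$ only in coordinates $k$ with $2^k\le s$, and
\begin{equation}\label{eq:laws}
\begin{gathered}
\pi(s,u(s,h,t))=t,\qquad u(s,h,\pi(s,h))=h,\\ u(s,u(s,h,t),t')=u(s,h,t').
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $T_\theta$ rotate a point of $[-1,1]^2$ clockwise by $\theta$ right angles and then rescale it to its original supremum norm. This is jointly Lipschitz, $T_\theta^{-1}=T_{-\theta}$, and $T_1(p,q)=(q,-p)$. For $s=2^k(1+\theta)$ with $0\le\theta\le1$, put
\[(p,q)=T_\theta(2^{1-k}h_{k-1},2^{-k}h_k),\qquad\pi(s,h)=sp.\]
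Let $u(s,h,t)$ be obtained from $h$ by replacing $(2^{1-k}h_{k-1},2^{-k}h_k)$ with $T_{-\theta}(t/s,q)$. At $s=2^{k+1}$ the two definitions agree: both give $\pi=2h_k$ and replace $h_k$ with $t/2$. For $s=0$ put $\pi=0$ and $u=h$. The identities \eqref{eq:laws} are clear. By scaling, the maps have the same Lipschitz constant on every slab $2^k\le s\le2^{k+1}$. They are continuous at $s=0$ because $|\pi|\le s$ and $\|u-h\|\le2s$. Their domains are convex, so they are Lipschitz.
\end{proof}

\begin{proposition}\label{prop:fibre}
Let $\varLambda$ be infinite, let $|\varGamma|\le2^{|\varLambda|}$, and put
\[\varOmega=\{(a,x)\in c_0^+(\varGamma)\times c_0(\varGamma):|x_\gamma|\le a_\gamma\text{ for all }\gamma\}.\]
There is a bi-Lipschitz bijection $\varOmega\times c_0(\varLambda)\to c_0^+(\varGamma)\times c_0(\varLambda)$ of the form $(a,x,y)\mapsto(a,\varTheta(a,x,y))$, with $\varTheta(a,0,0)=0$.
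\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:colour} with $\ell$ injective. Below, $C$ denotes an absolute constant.

\emph{Step 1: coordinates indexed by $\varGamma$.} For $a\in c_0^+(\varGamma)$ and a bounded family $z=(z_c)_{c\in\CC}$, define
\begin{align*}
v_\gamma(a)&=\big(\min\{2\rho_{\gamma,c}(a),1\}\big)_{c\in\CC},\\
m_\gamma(a,z)&=2\int_{1/2}^1\max\{z_c:\rho_{\gamma,c}(a)>\tau\}\,d\tau,
\end{align*}
where $\max\emptyset=0$. The vectors $v_\gamma(a)$ have disjoint finite supports and only finitely many are nonzero. The function $m_\gamma(a,\cdot)$ is positively homogeneous and $1$-Lipschitz, and it depends only on coordinates where $v_\gamma(a)$ equals $1$. By Lemma \ref{lem:colour}(3),
\begin{equation}\label{eq:equiv}
m_\gamma(a,z+tv_\gamma(a))=m_\gamma(a,z)+t\qquad\text{if }a_\gamma\ge1.
\end{equation}
Moreover
\begin{equation}\label{eq:mlip}
|m_\gamma(a,z)-m_\gamma(b,z)|\le C\|a-b\|\,\|z\|.
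\end{equation}
Indeed, if $z\ge0$, then the integrands lie in $[0,\|z\|]$, and the integrand for $a$ at $\tau+8\|a-b\|$ is at most the integrand for $b$ at $\tau$. The general case follows from $m_\gamma(a,z)=m_\gamma(a,z+\|z\|\mathbf1)-\|z\|m_\gamma(a,\mathbf1)$.

For $z\in c_0(\CC)$ put
\[r(a,z)=z-\sum_\gamma m_\gamma(a,z)v_\gamma(a),\qquad N_a(z)=\max\Big\{\|r(a,z)\|,\ \sup_\gamma|m_\gamma(a,z)|\Big\}.\]
Then $N_a$ is positively homogeneous and $\frac12\|z\|\le N_a(z)\le2\|z\|$. When two parameters $a,b$ are compared, at most two indices $\gamma$ contribute to any one coordinate of $r$. So \eqref{eq:mlip} gives
\begin{equation}\label{eq:Nlip}
|N_a(z)-N_b(z')|\le C(\|z-z'\|+\|a-b\|\,\|z\|).
\end{equation}
It follows that the radial bijections $R_az=z\|z\|/N_a(z)$, with $R_a0=0$, and their inverses $z\mapsto zN_a(z)/\|z\|$ satisfy an estimate of the form \eqref{eq:Nlip} as well.

\emph{Step 2: all scales at once.} Let
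\begin{align*}
Q&=\{q\in c_0(\Z,c_0(\CC)):\|q_k\|\le2^k\text{ for all }k\},\\
D_a&=\{z\in c_0(\Z,c_0(\CC)):N_{2^{-k}a}(z_k)\le2^k\text{ for all }k\},
\end{align*}
and $D=\{(a,z):z\in D_a\}$. At level $k$ the factor $2^{-k}$ in the parameter cancels the size $2^k$ of the vector. Hence
\begin{equation}\label{eq:radial}
(a,q)\longmapsto\big(a,(R_{2^{-k}a}q_k)_k\big)
\end{equation}
is a bi-Lipschitz bijection from $c_0^+(\varGamma)\times Q$ onto $D$. For the same reason the maps
\[h_\gamma:D\to H,\qquad h_\gamma(a,z)=\big(m_\gamma(2^{-k}a,z_k)\big)_{k\in\Z},\]
are Lipschitz, uniformly in $\gamma$. For $z\in D_a$ and $(a,x)\in\varOmega$ put $d_\gamma=u(a_\gamma,h_\gamma(a,z),x_\gamma)-h_\gamma(a,z)$ and
\[\varPi(a,z)=\big(\pi(a_\gamma,h_\gamma(a,z))\big)_{\gamma},\qquad U(a,z,x)_k=z_k+\sum_\gamma d_{\gamma,k}\,v_\gamma(2^{-k}a).\]
Here $|d_{\gamma,k}|\le2^{k+1}$, and $d_{\gamma,k}=0$ unless $2^{-k}a_\gamma\ge1$. Thus $\varPi$ and $U$ are Lipschitz, and $(a,\varPi(a,z))\in\varOmega$. By \eqref{eq:equiv} and the disjointness of supports, passing from $z$ to $U(a,z,x)$ replaces each $h_\gamma$ with $u(a_\gamma,h_\gamma,x_\gamma)$ and leaves each $r(2^{-k}a,z_k)$ unchanged. Therefore $U(a,z,x)\in D_a$. Since these data determine a point of $D_a$, the maps $\varPi$ and $U$ inherit the identities \eqref{eq:laws}. Also $\varPi(a,0)=0$ and $U(a,0,0)=0$.

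\emph{Step 3: a shift.} Given $(a,x)\in\varOmega$ and $(z^n)_{n\ge1}\in c_0(\N,D_a)$, put
\[x^0=x,\qquad x^n=\varPi(a,z^n),\qquad\tilde z^n=U(a,z^n,x^{n-1}).\]
By \eqref{eq:laws}, the map $(x,(z^n))\mapsto(\tilde z^n)$ is a bijection onto $c_0(\N,D_a)$, with inverse given by $x^{n-1}=\varPi(a,\tilde z^n)$ and $z^n=U(a,\tilde z^n,x^n)$. Both maps are Lipschitz jointly in $a$ and the other variables, and both fix $0$. Now $c_0(\N,Q)$ is isometric to $Q$. Using \eqref{eq:radial}, we obtain a bijection as in the statement, with $Q$ in place of $c_0(\varLambda)$.

Finally, Lemma \ref{lem:cone} and scaling give $[-2^k,2^k]\times c_0\approx c_0$ with constants independent of $k$. Taking the $c_0$-product over $\Z\times\CC$ gives $Q\times c_0(\varLambda)\approx c_0(\varLambda)$. It remains to multiply our bijection by the identity of $c_0(\varLambda)$.
\end{proof}

For $x\in C(K,c_0(\varGamma))$ we write $\nu(x)=(\max_{t\in K}|x_\gamma(t)|)_\gamma$. This defines a $1$-Lipschitz map into $c_0^+(\varGamma)$. In a free space we may average over a random choice of $\ell$, and this removes all restrictions on the size of $\varGamma$.

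\begin{proposition}\label{prop:random}
For every compactum $K$ and every infinite set $\varGamma$,
\[\F\big(C(K,c_0(\varGamma))\big)\cpl\F\big(C(K,c_0)\oplus c_0(\varGamma)\big).\]
\end{proposition}

\begin{proof}
Take $\varLambda=\N$, so that $J=\CC\times\Z$ is countable. By Lemma \ref{lem:cone} it suffices to prove $\F(M)\cpl\F(N)$, where
\[M=C(K,c_0^+(\varGamma)),\qquad N=C(K,c_0^+(J))\times c_0^+(\varGamma\times J).\]
Given $\ell:\varGamma\to\{0,1\}^\N$ and $x\in M$, put $a=\nu(x)$ and $f_\ell(x)=(y,w)$, where for $j=(c,k)$
\[w_{\gamma,j}=\min\{a_\gamma,2^{k+1}\rho_{\gamma,c}(2^{-k}a)\},\qquad y_j(t)=\max_\gamma\min\{x_\gamma(t),w_{\gamma,j}\}.\]
By Lemma \ref{lem:colour}(1), $f_\ell$ maps $M$ into $N$. It is $16$-Lipschitz and fixes $0$. Define a $1$-Lipschitz map $g:N\to M$, independent of $\ell$, by
\[g(y,w)_\gamma(t)=\max_j\min\{y_j(t),w_{\gamma,j}\}.\]
If $\ell$ is injective on the support of $a$, then $\max_jw_{\gamma,j}=a_\gamma$ by Lemma \ref{lem:colour}(3), applied at the level $k$ with $2^k\le a_\gamma<2^{k+1}$. Lemma \ref{lem:colour}(2) then gives $g(f_\ell(x))=x$.

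Let the points $\ell(\gamma)$ be independent and uniformly distributed. Fix $x$, and let $S$ be the countable support of $a$. Then $\ell$ is almost surely injective on $S$. The vector $w$ lies in the separable space $c_0(S\times J)$, its coordinates are Borel functions of $\ell|_S$, and $y$ is a continuous function of $w$. So the Bochner integral
\[h(x)=\int\delta(f_\ell(x))\,d\ell\in\F(N)\]
exists. The map $h$ is $16$-Lipschitz, and the linear extension of $\delta\circ g$ sends $h(x)$ to $\delta(x)$. Hence the identity of $\F(M)$ factors through $\F(N)$.
\end{proof}

The next result extends to all ordinal intervals two classical facts about separable $C(K)$ spaces, due to Lindenstrauss \cite{Lin} and Aharoni \cite{Ah}.

\begin{proposition}\label{prop:aharoni}
If $\beta$ has infinite cardinality $\kappa$, then $C(\beta)$ is an absolute Lipschitz retract and admits a bi-Lipschitz embedding into $c_0(\kappa,C(\kappa))$.
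\end{proposition}

\begin{proof}
For $g\in\ell_\infty([0,\beta])$ let $g^*$ and $g_*$ be its upper and lower semicontinuous envelopes. Put $d=\frac12\|g^*-g_*\|$, $l=g^*-d$, $u=g_*+d$ and
\[h(\xi)=\sup_{\xi\le\eta\le\beta}\min\Big\{l(\eta),\inf_{[\xi,\eta]}u\Big\}.\]
Then $l\le h\le u$, the map $g\mapsto h$ is $2$-Lipschitz, and $h=g$ if $g$ is continuous. Let $\tau\le\beta$ be a limit ordinal and $\varepsilon>0$. If $\xi<\tau$ is large enough, then $l\le h(\tau)+\varepsilon$ and $u\ge h(\tau)-\varepsilon$ on $[\xi,\tau]$. The terms with $\eta<\tau$ in the formula for $h(\xi)$ are then at most $h(\tau)+\varepsilon$, and the remaining terms have supremum $\min\{h(\tau),\inf_{[\xi,\tau]}u\}$. So $|h(\xi)-h(\tau)|\le\varepsilon$. Thus $g\mapsto h$ is a Lipschitz retraction onto $C(\beta)$.

For the embedding we build a tree of clopen intervals with root $[0,\beta]$. Each node $I=[\xi,\tau]$ receives a closed subset $S_I$ and some children.
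\begin{itemize}
\item If $\xi=\tau$, then $S_I=I$ and there are no children.
\item If $\xi<\tau=\tau'+1$, then $S_I=\{\tau',\tau\}$ and the only child is $[\xi,\tau']$.
\item If $\tau$ is a limit, choose a continuous increasing sequence $(\tau_i)_{i<\operatorname{cf}\tau}$ cofinal in $[\xi,\tau)$. Then $S_I=\{\tau_i\}_i\cup\{\tau\}$, and the children are $[\xi,\tau_0]$ and the intervals $(\tau_i,\tau_{i+1}]$.
\end{itemize}
The children of $I$ are disjoint and cover $I\setminus S_I$, and their maxima lie in $S_I\setminus\{\tau\}$. Hence there is no infinite branch. There are at most $\kappa$ nodes, and each $C(S_I)$ embeds isometrically into $C(\kappa)$.

For $x\in C(\beta)$ and $k\in\Z$ put
\[o_I(x)=\diam x(I),\qquad y_{I,k}(x)=\min\{o_I(x),2^k\}\,\big(e^{\mathrm ix/2^k}-1\big)\big|_{S_I}.\]
Since $x$ is a uniform limit of step functions, each node has only finitely many children $I$ with $o_I(x)\ge\varepsilon$. By K\"onig's lemma, $(o_I(x))_I$ is a null family. So is $(y_{I,k}(x))_{I,k}$, because $\|y_{I,k}(x)\|\le\min\{2o_I(x),2^{k+1},2^{-k}o_I(x)\|x\|\}$. Separating real and imaginary parts, we may therefore regard
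\[f(x)=\big(x(\beta),(o_I(x))_I,(y_{I,k}(x))_{I,k}\big)\]
as a $5$-Lipschitz map into $c_0(\kappa,C(\kappa))$.

Suppose that $R=\|x-x'\|=|x(t)-x'(t)|>0$ and $\|f(x)-f(x')\|\le R/100$. If $o_I(x)<R/10$, then $x-x'$ varies by less than $0.21R$ on $I$. Looking at the coordinate $x(\beta)$, we see that this cannot happen at the root. Consider the finite chain of nodes containing $t$, and let $I$ be the last one with $o_I(x)\ge R/10$. Either $t\in S_I$, or the next node of the chain has its maximum in $S_I$. In both cases there is $r\in S_I$ with $0.79R\le|x(r)-x'(r)|\le R$. If $R\le2^k<2R$, then $|e^{\mathrm ix(r)/2^k}-e^{\mathrm ix'(r)/2^k}|\ge0.39$, and so
\[\|y_{I,k}(x)-y_{I,k}(x')\|\ge0.039R-0.02R>R/100.\]
This contradiction shows that $f$ is a bi-Lipschitz embedding.
\end{proof}

We now turn to the obstructions. The first step turns an embedding into a finite combinatorial object. Testing maps on step functions with interlaced jumps, with the help of stationary sets, is an idea found in \cite{PHK,Kal}.

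A \emph{word} in a Banach space $E$ is a finite sequence $w=(w_0,\dots,w_m)$ with $\|w_i-w_{i-1}\|\le1$ for $1\le i\le m$. A \emph{path} for two words $w,w'$, with last indices $m,m'$, is a lattice path $P$ from $(0,0)$ to $(m,m')$ with steps $(1,0)$ and $(0,1)$. Its cost is $\cost_P(w,w')=\max_{(i,j)\in P}\|w_i-w'_j\|$.

\begin{lemma}\label{lem:words}
Let $\kappa$ be regular and uncountable, let $E,G$ be Banach spaces, and let $D\subset G$ be dense with $|D|<\kappa$. Suppose that $C(\kappa,E)$ admits a coarse Lipschitz embedding into $C(\kappa,G)$. Then there are $L\ge1$ and points $\phi(w,i)\in D$, one for each word $w$ in $E$ and each index $i$ of $w$, such that:
\begin{enumerate}[\rm(a)]
\item if $P$ is a path for $w,w'$ and $(i,j)\in P$, then
\[\|\phi(w,i)-\phi(w',j)\|\le L(\cost_P(w,w')+1);\]
\item if $P$ is a path for $w,w$, then
\[\cost_P(w,w)\le\max_{(i,j)\in P}\|\phi(w,i)-\phi(w,j)\|+9L.\]
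\end{enumerate}
\end{lemma}

\begin{proof}
Continuous step functions with values in $D$ are dense in $C(\kappa,G)$. So we may assume that the embedding $f$ takes its values among them and satisfies \eqref{eq:coarse}. For such a function $y$ and $\xi<\kappa$, write $y^\xi(t)=y(\min\{t,\xi\})$. If $\xi$ is a limit ordinal, then $y^\xi$ is determined by finitely many ordinals below $\xi$ and finitely many points of $D$.

Fix a word $w$ with last index $m$. For $\bar\xi=(\xi_1<\dots<\xi_m)$ in $\kappa$, let $x(w,\bar\xi)$ equal $w_0$ on $[0,\xi_1]$ and $w_i$ on $(\xi_i,\xi_{i+1}]$, where $\xi_{m+1}=\kappa$. By downward induction on the length $i\le m$ of an increasing tuple $\sigma$ in $\kappa$, we define a step function $y_\sigma$ and a list $l_\sigma\in D^{m-i+1}$. For $i=m$, put $y_\sigma=f(x(w,\sigma))$ and $l_\sigma=(y_\sigma(\kappa))$. For $i<m$, Fodor's lemma and the inequality $|D|<\kappa$ give a stationary set $S_\sigma$ above $\sigma$ such that $(y_{\sigma\xi})^\xi$ and $l_{\sigma\xi}$ do not depend on $\xi\in S_\sigma$. Put $y_\sigma=(y_{\sigma\xi})^\xi$ and $l_\sigma=(y_\sigma(\kappa),l_{\sigma\xi})$ for such $\xi$. Finally, define $\phi$ by $l_\emptyset=(\phi(w,0),\dots,\phi(w,m))$.

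Call $\bar\xi$ \emph{admissible} for $w$ if $\xi_{i+1}\in S_{\bar\xi|i}$ for all $i<m$. In that case $f(x(w,\bar\xi))=y_{\bar\xi|i}$ on $[0,\xi_{i+1}]$ for every $i\le m$. Moreover $y_{\bar\xi|i}$ is constantly equal to $\phi(w,i)$ from some ordinal $b(\bar\xi|i)<\kappa$ on.

Finitely many admissible tuples, possibly for different words, can be built simultaneously, one entry at a time and in any prescribed order. We take each new entry larger than all earlier entries, and larger than the ordinals $b(\cdot)$ of all initial segments built so far, including the empty ones. Then each of the tuples $\bar\xi$, with its word $w$, has the following property.
\begin{itemize}
\item[$(*)$] If $\eta$ is $\kappa$ or one of the chosen ordinals, and exactly $i$ entries of $\bar\xi$ are smaller than $\eta$, then $f(x(w,\bar\xi))=\phi(w,i)$ on $[\eta,\xi_{i+1}]$.
\end{itemize}

For (a), build $\bar\xi$ for $w$ and $\bar\xi'$ for $w'$ in the order given by the steps of $P$. The distance between $x(w,\bar\xi)$ and $x(w',\bar\xi')$ is $\cost_P(w,w')$. By $(*)$, for each $(i,j)\in P$ their images take the values $\phi(w,i)$ and $\phi(w',j)$ at a common point. So (a) follows from \eqref{eq:coarse}.

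For (b), do the same with $w'=w$, and build two more admissible tuples along the way: choose $\tilde\xi_i$ immediately after $\xi_i$, and $\tilde\xi'_j$ immediately after $\xi'_j$. Let $y,y',\tilde y$ be the images under $f$ that correspond to $\bar\xi$, $\bar\xi'$ and $(\tilde\xi_i)$. Since $w$ is a word, $\|y-\tilde y\|\le2L$. For $i\geq1$, property $(*)$ gives $\tilde y=\phi(w,i-1)$ on $[\xi_i,\tilde\xi_i]$ and $y=\phi(w,i)$ on $[\tilde\xi_i,\xi_{i+1}]$. Hence $\|y(t)-\phi(w,i)\|\le4L$ for $t\in(\xi_i,\xi_{i+1}]$, and the same holds for $y'$ and $\bar\xi'$. Up to the first chosen ordinal we have $y=y_\emptyset=y'$, and after it $y_\emptyset=\phi(w,0)$. Therefore $\|y-y'\|\le\max_P\|\phi(w,i)-\phi(w,j)\|+8L$, and (b) follows from \eqref{eq:coarse}.
\end{proof}

The point $\phi(w,i)$ may depend on the whole word. The next lemma shows that, when $G$ has finite dimension, this dependence must become local at some scale. A \emph{curve} in $E$ is a continuous piecewise affine map $[0,1]\to E$.

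\begin{lemma}\label{lem:curves}
Let $E,G$ be finite-dimensional and let $L\ge1$. Suppose that a map $\varPhi\zeta:[0,1]\to G$ is assigned to each curve $\zeta$ in $E$, in such a way that
\begin{enumerate}[\rm(i)]
\item $\|\varPhi\zeta-\varPhi\zeta'\|_\infty\le L\|\zeta-\zeta'\|_\infty$;
\item $\diam\zeta(J)\le\diam\varPhi\zeta(J)\le L\diam\zeta(J)$ for each interval $J\subset[0,1]$.
\end{enumerate}
Then $\dim E\le\dim G$.
\end{lemma}

\begin{proof}
Let $B$ be the unit ball of $E$, with normalized Lebesgue measure. Fix $M\ge2$ and nondegenerate closed intervals $J_1<\dots<J_M$ in $(0,1)$. For $a\in E^M$, let $p_a$ be the curve which equals $a_i$ on $J_i$, vanishes at $0$ and $1$, and is affine on the gaps. It depends linearly on $a$, and $\|p_a\|_\infty=\max_i\|a_i\|$.

Fix $n\ge2$. Given $i_1,\dots,i_n\in\{1,\dots,M\}$, put $I_0=[0,1]$ and $I_k=\iota_{k-1}(J_{i_k})$, where $\iota_{k-1}$ is the increasing affine map of $[0,1]$ onto $I_{k-1}$. Given also $a^1,\dots,a^n\in B^M$, put
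\[\zeta_k=\sum_{l=1}^kn^{-l}\,p_{a^l}\circ\iota_{l-1}^{-1},\qquad u=\varPhi\zeta_n(\min I_n),\]
where the $l$-th summand is zero outside $I_{l-1}$. The curve $\zeta_k$ is constant on $I_k$, and by (ii) so is $\varPhi\zeta_k$.

By (i), $u$ is a Lipschitz function of $(a^1,\dots,a^n)$. Let $\partial_{k,j}u:E\to G$ be its partial derivative with respect to $a^k_j$. Changing the variables $a^k_j$ with $j\ne i_k$ changes $\zeta_n$ only on $I_{k-1}\setminus I_k$, and these sets are disjoint for different $k$. So at every point of differentiability, (i) gives
\[\Big\|\sum_k\sum_{j\ne i_k}n^k\,\partial_{k,j}u\,(h^k_j)\Big\|\le L\qquad\text{for all }h^k_j\in B.\]
Testing with the coordinate functionals of an Auerbach basis of $G$, we get
\[\sum_{k=1}^n\sum_{j\ne i_k}n^k\|\partial_{k,j}u\|\le L\dim G\qquad\text{almost everywhere.}\]
Average over all the $i_l$ and $a^l$. We find a level $k$, and values of $i_l$ and $a^l$ for $l\ne k$, such that the average of $n^k\sum_{j\ne i_k}\|\partial_{k,j}u\|$ over $i_k$ and $a^k$ is at most $L\dim G/n$. Fix these values.

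Let $g$ be the value of $\varPhi\zeta_{k-1}$ on $I_{k-1}$. Taking $a^k=a$ and $i_k=i$, put
\[\varPsi_n(a,t)=n^k\big(\varPhi\zeta_k(\iota_{k-1}(t))-g\big),\qquad u_{n,i}(a)=n^k(u-g).\]
These maps are $L$-Lipschitz in $a$, and $\varPsi_n(0,\cdot)=0$. By (ii),
\begin{equation}\label{eq:osc}
\diam p_a(J)\le\diam\varPsi_n(a,J)\le L\diam p_a(J)
\end{equation}
for all intervals $J$. By (i), $\|u_{n,i}(a)-\varPsi_n(a,t)\|\le L/(n-1)$ for $t\in J_i$. By the choice of $k$, the partial derivatives of $u_{n,i}$ with respect to $a_j$, $j\ne i$, tend to $0$ in $L_1(B^M)$ as $n\to\infty$.

By the Arzel\`a--Ascoli theorem, a subsequence of $(\varPsi_n)$ converges uniformly on $B^M\times[0,1]$ to a map $\varPsi$ which satisfies \eqref{eq:osc}. For $t\in J_i$, the function $\varPsi(\cdot,t)$ is the uniform limit of the $u_{n,i}$ along this subsequence. Its distributional derivatives with respect to $a_j$, $j\neq i$, therefore vanish. So $\varPsi(a,t)=F_i(a_i)$ for $t\in J_i$, where $F_i:B\to G$ is $L$-Lipschitz and $F_i(0)=0$. If all the $a_i$ are equal, then $p_a$ is constant on the convex hull $J$ of $J_1\cup\dots\cup J_M$. Hence, by \eqref{eq:osc}, all the $F_i$ are the same map $F$.

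Given $v,v'\in B$, let $a_1=v,\dots,a_M=v'$ be equally spaced on the segment $[v,v']$. Applying \eqref{eq:osc} to $J$ and to the intervals between consecutive $J_i$, we obtain
\[\|v-v'\|\le\diam F([v,v'])+\frac{4L}{M-1}.\]
Now let $M\to\infty$ and use compactness again. We get an $L$-Lipschitz map $F:B\to G$ with $\|v-v'\|\le\diam F([v,v'])$ for all $v,v'\in B$. At an interior point $v$ where $F$ is differentiable, $\|h\|\le\|F'(v)h\|$ for all $h\in E$.
\end{proof}

In part (2) below we use the Erd\H os--Rado theorem, whose role in embedding problems goes back to \cite{PR}.

\begin{proposition}\label{prop:rigid}
Let $\kappa$ be regular and uncountable. There is no coarse Lipschitz embedding of $C(\kappa,E)$ into $C(\kappa,G)$ in either of the following cases:
\begin{enumerate}[\rm(1)]
\item $\dim G<\dim E<\infty$;
\item $G=c_0(\lambda)$ and $E=c_0(\mu)$, where $\omega\le\lambda<\kappa$ and $\mu\ge\beth_\omega(\lambda)$.
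\end{enumerate}
\end{proposition}

\begin{proof}
Suppose there is one. Take $L$ and $\phi$ from Lemma \ref{lem:words}, with $D$ countable in case (1) and $|D|=\lambda$ in case (2).

(1) Let $w,w'$ be words of equal length. The staircase path through the points $(i,i)$ gives
\begin{equation}\label{eq:w1}
\|\phi(w,i)-\phi(w',i)\|\le L\big(\max_l\|w_l-w'_l\|+2\big).
\end{equation}
For $i<j$, consider the path for $w,w$ which follows the staircase to $(i,i)$, goes straight to $(j,i)$, then straight to $(j,j)$, and then follows the staircase again. By (a), consecutive points $\phi(w,l)$ are at distance at most $2L$. So (a) and (b), applied to this path, give
\begin{align}
\|\phi(w,i)-\phi(w,j)\|&\le L\big(\diam\{w_i,\dots,w_j\}+2\big),\label{eq:w2}\\
\|w_i-w_j\|&\le\diam\{\phi(w,i),\dots,\phi(w,j)\}+11L.\label{eq:w3}
\end{align}
If $\zeta$ is a curve in $E$, then $w^N=(N\zeta(i/N^2))_{0\le i\le N^2}$ is a word for all large $N$. Let $0^N$ be the zero word of the same length. Fix a free ultrafilter $\mathcal U$ on $\N$ and put
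\[\varPhi\zeta(t)=\lim_{\mathcal U}\frac1N\big(\phi(w^N,\lfloor tN^2\rfloor)-\phi(0^N,0)\big).\]
The terms are bounded, by \eqref{eq:w1} and \eqref{eq:w2}, and the convergence is uniform in $t$, by \eqref{eq:w2}. Now \eqref{eq:w1} gives condition (i) of Lemma \ref{lem:curves}, while \eqref{eq:w2} and \eqref{eq:w3} give condition (ii). Hence $\dim E\le\dim G$, a contradiction.

(2) Fix an integer $N>12L$ and put $h_k=\min\{k,2N-k\}$. To ordinals $\gamma_0<\dots<\gamma_{2N}<\mu$ we associate the word
\[w_{2Nk+r}=\min\{h_k,h_r\}\,e_{\gamma_k},\qquad0\le k\le2N,\quad0\le r<2N.\]
It consists of excursions in the directions $e_{\gamma_k}$, whose heights rise slowly from $0$ to $N$ and fall back to $0$. Let $m$ be its last index. Colour $\{\gamma_0,\dots,\gamma_{2N}\}$ by $(\phi(w,i))_{i\le m}\in D^{m+1}$. The Erd\H os--Rado theorem states that $\beth_{2N}(\lambda)^+\to(\lambda^+)^{2N+1}_\lambda$. So there are $\gamma_0<\dots<\gamma_{2N+1}$ such that the words $w$ and $w'$, built from the first and from the last $2N+1$ of them, satisfy $\phi(w,\cdot)=\phi(w',\cdot)$.

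Let $P$ go straight from $(0,0)$ to $(2N,0)$, follow a staircase through the points $(i+2N,i)$ to $(m,m-2N)$, and go straight to $(m,m)$. Since $\|w_{i+2N}-w'_i\|\le1$, and the first and last excursions are zero, $\cost_P(w,w')\le2$. By (a), $\|\phi(w,i)-\phi(w,j)\|\le3L$ for $(i,j)\in P$. By (b), $\cost_P(w,w)\le12L$. But $P$ matches the value $Ne_{\gamma_N}$ of $w$ with its value $(N-1)e_{\gamma_{N-1}}$, so $\cost_P(w,w)\ge N$. This is a contradiction.
\end{proof}

Our last auxiliary result relies on the convex Szlenk index of \cite{GKL}. For a weak$^*$ compact set $A\subset X^*$, let $s_\varepsilon(A)$ consist of the points of $A$ all of whose relative weak$^*$ neighbourhoods have diameter at least $\varepsilon$. Put $A_0=B_{X^*}$, let $A_{\xi+1}$ be the weak$^*$ closed convex hull of $s_\varepsilon(A_\xi)$, and take intersections at limit ordinals. We use three known facts.
\begin{enumerate}[(F1)]
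\item If $X^*$ is separable and $\operatorname{Sz}(X)$ is the Szlenk index of $X$, then $A_{\operatorname{Sz}(X)}=\emptyset$ for every $\varepsilon>0$ \cite{LPR}.
\item If $\alpha$ is countable and $\omega^{\omega^\eta}\le\alpha<\omega^{\omega^{\eta+1}}$, then $\operatorname{Sz}(C(\alpha))=\omega^{\eta+1}$ \cite{Sam}.
\item If $K$ is a countable compactum, then every real Lipschitz function on $C(K)$ is Fr\'echet differentiable outside a $\Gamma$-null set \cite{LP}.
\end{enumerate}
The $\Gamma$-null sets of $X$ form a $\sigma$-ideal. By definition, such a set meets residually many $C^1$ surfaces $[0,1]^\N\to X$ in parameter measure zero. Approximating the surface $t\mapsto x+t_1v$ and using Fubini's theorem, we find $C^1$ paths $g:[0,1]\to X$, as close as we wish to $t\mapsto x+tv$ in the $C^1$ norm, that avoid the set for almost every $t$.

\begin{proposition}\label{prop:szlenk}
If $\alpha\le\beta$ are infinite ordinals and $C(\alpha)\approx C(\beta)$, then $\beta<\alpha^\omega$.
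\end{proposition}

\begin{proof}
Let $f:C(\alpha)\to C(\beta)$ be a $1$-Lipschitz bijection whose inverse is $(1/\varepsilon)$-Lipschitz, and suppose that $\beta\ge\alpha^\omega$.

We first reduce to countable ordinals. Let $\mathcal M$ be a countable elementary submodel of a large $H(\chi)$, containing $\alpha,\beta$ and $f$, and let $\pi$ be its transitive collapse. Then $f$ maps the closure of $\mathcal M\cap C(\alpha)$ onto the closure of $\mathcal M\cap C(\beta)$. The first closure is the closed span of the functions $\mathbf1_{[0,\xi]}$ with $\xi\in\mathcal M$ and $\xi\le\alpha$, so it is isometric to $C(\pi(\alpha))$. Likewise the second is isometric to $C(\pi(\beta))$. Ordinal exponentiation is absolute, so $\pi(\beta)\ge\pi(\alpha)^\omega$. We may thus assume that $\alpha$ and $\beta$ are countable.

Put $X=C(\alpha)$, and $f_l(x)=f(x)(l)$ for $l\le\beta$. Let $Z$ be the set of points where all the $f_l$ are Fr\'echet differentiable. Its complement is $\Gamma$-null, by (F3). For $x\in Z$ and $l\ne l'$ we have
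\begin{equation}\label{eq:sep}
\|f_l'(x)-f_{l'}'(x)\|\ge\varepsilon.
\end{equation}
To see this, take $y\in C(\beta)$ of norm one with $y(l)-y(l')=1$. For $t>0$, the point $f^{-1}(f(x)+ty)$ lies within $t/\varepsilon$ of $x$, and there $f_l-f_{l'}$ exceeds its value at $x$ by $t$.

We claim that $f_l'(x)\in A_\xi$ whenever $x\in Z$ and $l$ belongs to the $\xi$-th Cantor--Bendixson derivative of $[0,\beta]$. Only the successor step needs proof. Let $l$ be the limit of distinct points $l_n$ of the $\xi$-th derivative. By \eqref{eq:sep} and the inductive hypothesis, for $x\in Z$ every weak$^*$ cluster point of $(f'_{l_n}(x))_n$ lies in $s_\varepsilon(A_\xi)$. So $A_{\xi+1}\ne\emptyset$, and its support function $p$ satisfies $\limsup_nf'_{l_n}(x)v\le p(v)$ for all $v\in X$. If a $C^1$ path $g$ lies in $Z$ for almost every $t$, Fatou's lemma gives
\[f_l(g(1))-f_l(g(0))=\lim_n\int_0^1f'_{l_n}(g(t))g'(t)\,dt\le\int_0^1p(g'(t))\,dt.\]
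Approximating segments by such paths, we get $f_l(x+v)-f_l(x)\le p(v)$ for all $x,v\in X$. By the Hahn--Banach theorem $f_l'(x)\in A_{\xi+1}$ for $x\in Z$, which proves the claim.

Let $\xi=\operatorname{Sz}(X)$. By (F2), $\alpha^\omega=\omega^\xi$. This point belongs to the $\xi$-th derivative of $[0,\beta]$, so $A_\xi\ne\emptyset$. That contradicts (F1).
\end{proof}

\section{Proof of main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:absorb}]
Suppose first that $\mu\le2^\lambda$. Put $X=C(K,c_0(\mu))$ and $Y=C(K,c_0(\lambda))$. Then $X\sim c_0(\mu)\oplus X\oplus Y$. By Lemma \ref{lem:cone} and the shear $(b,x)\mapsto(b+\nu(x),x)$,
\[X\approx c_0^+(\mu)\times X\times Y\approx\{(a,x,y)\in c_0^+(\mu)\times X\times Y:\nu(x)\le a\}.\]
The condition $\nu(x)\le a$ says exactly that $(a,x(t))\in\varOmega$ for all $t\in K$. So Proposition \ref{prop:fibre} can be applied pointwise, and
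\[(a,x,y)\longmapsto\big(a,\ t\mapsto\varTheta(a,x(t),y(t))\big)\]
is a bi-Lipschitz bijection from the last set onto $c_0^+(\mu)\times Y$. By Lemma \ref{lem:cone} again, $X\approx Y\oplus c_0(\mu)$.

In general $\mu\le\beth_n(\lambda)$ for some $n$. Apply the first case to consecutive terms of the sequence $\min\{\mu,\beth_j(\lambda)\}$, $0\le j\le n$, and absorb the extra summands into $c_0(\mu)$.
\end{proof}

For the remaining proofs, fix an infinite cardinal $\kappa$, and put $X_\lambda=C(\kappa,c_0(\lambda))$ for cardinals $1\le\lambda\le\kappa$. We recall two standard isomorphisms:
\begin{equation}\label{eq:standard}
C(\kappa\cdot\lambda)\sim X_\lambda,\qquad C(\kappa)\sim C(\kappa)\oplus c_0(\kappa).
\end{equation}
Both follow from the decomposition $C(\xi\cdot\eta)\sim C(\eta)\oplus c_0(|\eta|,C(\xi))$ for infinite $\xi$, obtained by restricting to the multiples of $\xi$. For the first, $C(\lambda)$ is absorbed by $C(\kappa)$ if $\lambda<\kappa$, and by $X_\kappa$ if $\lambda=\kappa$. For the second, $\kappa=\omega\cdot\kappa$ if $\kappa$ is uncountable, and the case $\kappa=\omega$ is clear. Theorem \ref{thm:absorb} and \eqref{eq:standard} give
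\begin{equation}\label{eq:Xlambda}
X_\mu\approx X_\lambda\qquad\text{if }\omega\le\lambda\le\mu\le\kappa\text{ and }\mu<\beth_\omega(\lambda).
\end{equation}
For $\alpha$ of cardinality $\kappa$, put $\lambda(\alpha)=\sem(\alpha)$ if $\sem(\alpha)\ne0$, and $\lambda(\alpha)=\kappa$ otherwise. By Theorem \ref{thm:linear} and \eqref{eq:standard},
\begin{equation}\label{eq:model}
C(\alpha)\sim X_{\lambda(\alpha)}\qquad\text{if }\kappa\le\alpha<\kappa^\omega.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
Let $\kappa=|\alpha|=|\beta|$. Each of $C(\alpha)$ and $X_{\lambda(\alpha)}$ admits a bi-Lipschitz embedding into the other. For $\alpha<\kappa^\omega$ this is \eqref{eq:model}. Otherwise $\lambda(\alpha)=\kappa$, the space $X_\kappa\sim C(\kappa^2)$ embeds linearly into $C(\alpha)$, and Proposition \ref{prop:aharoni} gives the opposite embedding. The same applies to $\beta$. So we may replace $C(\alpha)$ and $C(\beta)$ with $X_{\lambda(\alpha)}$ and $X_{\lambda(\beta)}$.

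Clearly (i) implies (ii). Assume (iii). Either $\lambda(\beta)\le\lambda(\alpha)$, and there is a linear embedding, or $\omega\le\lambda(\alpha)<\lambda(\beta)<\beth_\omega(\lambda(\alpha))$, and \eqref{eq:Xlambda} applies. Thus (i) holds.

Assume that (iii) fails. Then $\kappa$ is regular and uncountable. If $\lambda(\alpha)=n$ is finite, then $X_{\lambda(\beta)}$ contains $X_{n+1}$, and Proposition \ref{prop:rigid}(1) shows that (ii) fails. If $\lambda(\alpha)$ is infinite, then $\beth_\omega(\lambda(\alpha))\le\lambda(\beta)\le\kappa$, and Proposition \ref{prop:rigid}(2) shows that (ii) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $C(\alpha)\approx C(\beta)$, then $\beta<\alpha^\omega$ by Proposition \ref{prop:szlenk}. In particular $|\alpha|=|\beta|$, and Theorem \ref{thm:embed}, applied in both directions, gives $\sem^*(\alpha)=\sem^*(\beta)$.

Conversely, assume both conditions and put $\kappa=|\alpha|=|\beta|$. If $\sem(\alpha)=\sem(\beta)$, the spaces are isomorphic by Theorem \ref{thm:linear}. Otherwise $\omega\le\sem(\alpha)<\sem(\beta)\le\kappa$ and $\sem(\beta)<\beth_\omega(\sem(\alpha))$. Then $\alpha<\kappa^2$, so that $\beta<\alpha^\omega=\kappa^\omega$. By \eqref{eq:model} and \eqref{eq:Xlambda},
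\[C(\alpha)\sim X_{\sem(\alpha)}\approx X_{\sem(\beta)}\sim C(\beta).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Let $\kappa\cdot\omega\le\alpha<\kappa^+$. Since $X_\omega\sim C(\kappa\cdot\omega)$ is complemented in $C(\alpha)$, we have $\F(X_\omega)\cpl\F(C(\alpha))$. By Proposition \ref{prop:aharoni}, $C(\alpha)$ is Lipschitz equivalent to a Lipschitz retract of $X_\kappa$. Together with Proposition \ref{prop:random} and \eqref{eq:standard}, this gives
\[\F(C(\alpha))\cpl\F(X_\kappa)\cpl\F(X_\omega\oplus c_0(\kappa))\sim\F(X_\omega).\]
The free space over a Banach space is isomorphic to its countable $\ell_1$-sum \cite[Theorem 3.1]{Kauf}. So $\F(C(\alpha))\sim\F(X_\omega)$, by Pe\l czy\'nski's decomposition method. Finally, if $\kappa=\omega$ or $\kappa$ is singular, and $\kappa\le\alpha<\kappa\cdot\omega$, then $C(\alpha)\sim C(\kappa\cdot\omega)$ by Theorem \ref{thm:linear}.
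\end{proof}

\end{document}
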